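\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
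\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Analytic families of invariant norms]{Analytic families of invariant norms over the universal family of crystalline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. From the periods of a family of two-dimensional non-ordinary crystalline representations of its Galois group we construct, by an explicit local formula, an analytic family of invariant norms on the associated locally algebraic representations of $\GL_2(K)$. There is no restriction on $p$, on $K$ or on the regular Hodge--Tate weights. For $K=\Q_p$ and $p\ge5$ we prove a converse: such a family of norms exists near a Berkovich point of type~2 if and only if the point lies under the admissible locus of Hartl and Hellmann. Finally we show that for $p\ge 5$ the universal Banach representation of $\GL_n(\Q_p)$ has no non-zero continuous linear form over its Banach--Hecke algebra unless the weight is $p$-restricted.
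\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be an extension of $\Q_p$ of degree $d$ with absolute Galois group $\sG_K$. Both sides of the hoped-for $p$-adic local Langlands correspondence come in families. On the Galois side, Hartl and Hellmann \cite{HH} construct the universal family of crystalline representations. It lives on an open substack, the \emph{admissible locus}, of the stack of weakly admissible filtered $\phi$-modules. On the side of $\GL_n(K)$, Schneider, Teitelbaum and Breuil \cite{ST,BS} attach to an algebraic representation a universal Banach representation $\widehat M$. It is a module over a Banach--Hecke algebra $\cB$, and its fibres are completions of locally algebraic representations. The characteristic polynomial of Frobenius defines a morphism $\alpha$ from the admissible locus to $\Sp\cB$.

Hartl and Hellmann ask whether the correspondence could be analytic, and whether the fibres of $\alpha$ are related to invariant norms \cite[\S\S\,1,\,10]{HH}. In this article we show for $n=2$ that the universal family does produce invariant norms, and that these vary analytically. For $K=\Q_p$ we show moreover that the admissible locus is the natural limit of such families.

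\smallskip

Let us recall earlier work. For $\GL_2(\Q_p)$, invariant norms were constructed from Galois representations by Berger and Breuil \cite{BB} and by Colmez \cite{Co}, and the correspondence now has a categorical form \cite{DEG}. For other fields, local arguments on the building give norms under restrictions on the weights or slopes; see \cite{Vi,dI,GK,As}. They make no use of the Hodge filtration. Patching \cite{CEGGPS} gives norms on automorphic components of deformation spaces and depends on global choices. The route to invariant norms followed in \cite{ST} and \cite{GK} is to find a basis of the universal module over the Hecke algebra. Where it works, it gives a single analytic family of norms on all of $\Sp\cB$.

\smallskip

We now state our results. A family $V$ of two-dimensional crystalline representations with regular weights over a reduced affinoid algebra $A$ gives a family $\BS(V)$ of locally algebraic representations of $\GL_2(K)$. A family of invariant norms on its fibres is called \emph{analytic} if it is the supremum of a pointwise bounded set of $A$-linear forms. The precise definitions are in Section~\ref{SecFam}. We attach to $V$ a Banach $A$-module $\Pi(V)$ with an isometric action of $\GL_2(K)$. It is built from $d$ copies of $V\otimes W(C^\flat)/W(\cO_{C^\flat})$.

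\medskip\noindent
{\bfseries Theorem~\ref{ThmA}.}
{\it Let $V$ be a non-ordinary family. Locally on $\Sp A$ there is an explicit equivariant map $\BS(V)\to\Pi(V)$ which is injective at every point. It defines an analytic family of invariant norms on $\BS(V)$.}

\medskip

The admissible locus contains every weakly admissible classical point, but not every weakly admissible Berkovich point. One might expect the missing points to be an accident of the Galois side. In fact the group sees them too. Let $K=\Q_p$, fix the determinant and the weights $0,h$, and let $\mathbb D$ be the Berkovich open unit disc parametrizing the irreducible crystalline representations $V_a$.

\medskip\noindent
{\bfseries Theorem~\ref{ThmB}.}
{\it Let $p\ge5$ and let $\eta\in\mathbb D$ be a point of type~$2$. An analytic family of invariant norms exists near $\eta$ if and only if $\eta$ lies under the admissible locus, and this holds if and only if the $V_a$ have only finitely many reductions near $\eta$.}

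\medskip

The obstruction propagates to every rank.

\medskip\noindent
{\bfseries Theorem~\ref{ThmC}.}
{\it Let $p\ge5$ and let $\widehat M$ be the universal Banach representation of $\GL_n(\Q_p)$ of highest weight $(\xi_1\ge\dots\ge\xi_n)$. If $\xi_i-\xi_{i+1}\ge p$ for some $i$, then every continuous $\cB$-linear map $\widehat M\to\cB$ is zero.}

\medskip

In particular $\widehat M$ has no orthonormal basis over $\cB$ for these weights, so the route of \cite{ST,GK} cannot reach them. For $n=2$ the bound is sharp, since in the remaining weights the universal module is free over the Hecke algebra; see \cite{Br,GK}.

\smallskip

For $d=1$ our construction is a version of Colmez's Kirillov model \cite[Chapitre~VI]{Co}. To pass to $d$ variables we use the product of $d$ Lubin--Tate periods. This is Fargues's Abel--Jacobi map \cite{Fa}, and the idea of applying it to $\GL_2(K)$ is due to Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS}, who work modulo $p$. The new ingredient is a determinant. The crystalline periods of $V$ have one polar part $e_\sigma$ for each embedding $\sigma$ of $K$. We show that $\bigwedge_\sigma e_\sigma$ is non-zero, and that it is divisible by the Hecke polynomial inside the locally analytic vectors. The quotient is a Hecke eigenvector. The converse rests on a compactness argument.

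We do not prove that different points of a fibre of $\alpha$ give inequivalent norms, nor that the completions are admissible. We construct no norms for $n\ge3$.

\bigskip\noindent
{\bf Notations:} Let $\pi$ be a uniformizer of $K$, let $k$ be its residue field, with $q=p^f$ elements, and put $K_0=W(k)[1/p]$. Let $C$ be the completion of $\overline K$ and let $\fm\subset\cO_{C^\flat}$ be the maximal ideal. We write $\Fr$ for the $p$-Frobenius and $t=\log[\epsilon]$ for Fontaine's period. The coefficient field $L$ is finite over $\Q_p$ and contains the Galois closure of $K$. Its ring of integers is $\cO$, with uniformizer $\varpi$ and residue field $k_L$. A breve denotes the completed maximal unramified extension. Let $\Sigma$ be the set of embeddings $\sigma\colon K\to L$, and define $0\le n(\sigma)<f$ by $\sigma|_{K_0}=\Fr^{-n(\sigma)}$. We set
\[
\bA=\cO\otimes_{W(k)}W(\cO_{C^\flat}),\qquad
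\bW=\cO\otimes_{W(k)}W(C^\flat),\qquad
\fn=\cO\otimes_{W(k)}W(\fm),
\]
and $\bB=L\otimes_{K_0}\bigcap_n\Fr^n(B^+_{\max})$. On all of these $\phi=1\otimes\Fr^f$ acts. The cyclotomic character $\chi_{\rm cyc}$ has Hodge--Tate weight $1$. Reduced affinoid algebras carry the supremum norm.

\section{Families of crystalline representations and of norms}\label{SecFam}

Fix positive integers $h=(h_\sigma)_{\sigma\in\Sigma}$ and a reduced affinoid $L$-algebra $A$. Put $G=\GL_2(K)$ and $G_0=\GL_2(\cO_K)$.

\begin{definition}
A \emph{family of type $h$} is the module $V=A^2$ with a continuous action $\sG_K\to\GL_2(A^\circ)$ such that for every $x\in\Sp A$ the fibre $V_x$ is crystalline with $\sigma$-Hodge--Tate weights $0$ and $h_\sigma$.
\end{definition}

Up to a twist this covers all regular weights. The pullback of the framed universal family of \cite[\S\,8]{HH} to a reduced affinoid in its crystalline part is of this form.

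By Berger and Colmez \cite[Corollaire~6.3.3]{BC}, the module of $\sG_K$-invariants in $V\otimes_A(A\hot_{\Q_p}B^+_{\max})[1/t]$ is projective of rank two over $A\otimes_{\Q_p}K_0$, and its fibres are the $D_{\rm cris}(V_x)$. Let $D$ be its component at $K_0\subset L$, and put $\Phi=\phi|_D$. As $D$ is finitely generated and $\Phi$ is bijective, we have
\[
D\subset V\hot_L t^{-m}\bB\qquad\text{for some }m.
\]
The map $\Fr^{n(\sigma)}$ identifies $D_x$ with the $\sigma$-component of $D_{\rm dR}(V_x)$. Let $F_{\sigma,x}\subset D_x$ be the line corresponding to ${\rm Fil}^0$. We shall see in Lemma~\ref{LemPolar} that these lines are the fibres of a subbundle $F_\sigma\subset D$. Weak admissibility gives
\begin{equation}\label{EqDet}
\Bigl|\,q\det\Phi\cdot\prod\nolimits_\sigma\sigma(\pi)^{h_\sigma-1}\Bigr|=1\qquad\text{at every point.}
\end{equation}

\begin{definition}
The family $V$ is \emph{non-ordinary} if at every point both eigenvalues of $\Phi$ have absolute value $>1$.
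\end{definition}

This holds if all $V_x$ are absolutely irreducible.

\begin{lemma}\label{LemEigen}
If $V$ is non-ordinary, then no eigenvector of $\Phi_x$ lies in all the lines $F_{\sigma,x}$, even after an extension of scalars.
\end{lemma}

\begin{proof}
Such a vector would generate a subobject with Hodge number $0$ and negative Newton number.
\end{proof}

Let $\Lambda=\bigotimes_\sigma\sigma\circ\Sym^{h_\sigma-1}$, an algebraic representation of $G$ over $L$. On the free module $A[G/G_0]$ we have the $G$-equivariant Hecke operators $T$ and $Z$ given by
\[
T[1]=\sum_{b\in\cO_K/\pi}\left[\begin{smallmatrix}\pi&b\\0&1\end{smallmatrix}\right]+\left[\begin{smallmatrix}1&0\\0&\pi\end{smallmatrix}\right],\qquad
Z[1]=\left[\begin{smallmatrix}\pi&0\\0&\pi\end{smallmatrix}\right].
\]
We define
\begin{equation}\label{EqBS}
{\rm sm}(V)=A[G/G_0]\big/\bigl(T-q\tr\Phi,\;Z-q\det\Phi\bigr),\qquad \BS(V)=\Lambda\otimes_L{\rm sm}(V).
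\end{equation}
This is the pullback along $\alpha$ of the universal locally algebraic representation. Its central character is unitary by \eqref{EqDet}. Each ${\rm sm}(V_x)$ is an unramified principal series generated by its spherical vector, so its proper quotients are at most one-dimensional. The subrepresentations of $\BS(V_x)$ are the tensor products of $\Lambda$ with those of ${\rm sm}(V_x)$.

\begin{definition}\label{DefAn}
Let $\Pi$ be an $A[G]$-module. An $A$-linear form $\Pi\to A$ is \emph{bounded} if it is bounded on every $G$-orbit. An \emph{analytic family of invariant norms} on $\Pi$ is given by a $G$-stable set $\mathcal F$ of $A$-linear forms such that $\{\ell(m):\ell\in\mathcal F\}$ is bounded for each $m\in\Pi$, and such that
\[
\|m\|_x=\sup\nolimits_{\ell\in\mathcal F}|\ell(m)(x)|
\]
is a norm on the fibre $\Pi_x$ for each $x\in\Sp A$.
\end{definition}

\section{Polar parts of periods}

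The modules $E^\circ=\bW/\bA$ and $\widetilde E^\circ=\bW/\fn$ are $\varpi$-adically complete and torsion free. Their reductions are $k_L\otimes_k C^\flat/\cO_{C^\flat}$ and $k_L\otimes_kC^\flat/\fm$. Let $E$ and $\widetilde E$ be the Banach spaces obtained by inverting $p$. Let $\cO_\cK$ be the $\varpi$-adic completion of the local ring $\cO[\phi]_{(\varpi)}$, and let $\cK$ be its fraction field.

\begin{lemma}\label{LemK}
The action of $\phi$ makes $E$ a Banach space over $\cK$. Moreover $\widetilde E^{\phi=1}=L$.
\end{lemma}

\begin{proof}
A non-zero element of $k[\phi]$ is an additive polynomial with coefficients in $k$. It is surjective on $C^\flat$ and the preimage of $\cO_{C^\flat}$ is $\cO_{C^\flat}$. So it is bijective on $C^\flat/\cO_{C^\flat}$. Every non-zero element of $k_L[\phi]$ divides one of $k[\phi]$, which proves the first claim. It follows that $\widetilde E^{\phi=1}$ lies in the kernel $L\otimes_{K_0}\breve K_0$ of $\widetilde E\to E$, whose invariants are $L$.
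\end{proof}

Call $\omega\in\bA$ \emph{regular} if its reduction modulo $\varpi$ is $1\otimes y$ with $0\ne y\in\fm$. Then $\omega$ is a unit of $\bW$, the ring $\bA/\omega$ is complete and torsion free, and multiplication by $\omega^{-1}$ identifies it with the $\omega$-torsion $E^\circ[\omega]$. Teichm\"uller lifts of elements of $\fm$ are nilpotent in $\bA/(p,\omega)$. Hence the projection extends to a continuous ring homomorphism $\bB\to(\bA/\omega)[1/p]$. We use the regular elements
\[
\mu_n=[\epsilon]^{1/p^n}-1,\qquad \xi_n=\mu_n/\mu_{n+1},\qquad
\xi_\sigma=[\pi^\flat]^{1/p^{n(\sigma)}}-\sigma(\pi).
\]
The map $1\otimes\Fr^n$ induces an isomorphism
\[
(\bA/\xi_n^m)[1/p]\;\cong\prod_{n(\sigma)=n}L\otimes_{\sigma,K}B^+_{\rm dR}/t^m,
\]
and the factor at $\sigma$ is $(\bA/\xi_\sigma^m)[1/p]$. So we may identify
\[
P_\sigma:=L\otimes_{\sigma,K}B_{\rm dR}/B^+_{\rm dR}=\bigcup\nolimits_m E[\xi_\sigma^m],\qquad P:=\bigoplus\nolimits_\sigma P_\sigma\subset E.
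\]
Since $\xi_n\equiv p\bmod\fn$, an element of $P$ has a unique lift to $\widetilde E$ which is killed by a power of $\xi_0\cdots\xi_{f-1}$. In this way we also regard $P$ as a subspace of $\widetilde E$. Let $\res\colon\bB[1/t]\to P$ be the sum of the polar parts at the $\xi_\sigma$. The fundamental exact sequence of $p$-adic Hodge theory, tensored with $L$, reads
\begin{equation}\label{EqFund}
0\longrightarrow L\longrightarrow\bB[1/t]^{\phi=1}\xrightarrow{\ \res\ }P\longrightarrow0.
\end{equation}

\begin{construction}
We also need the polar part along all the zeros of $\mu_n$ at once. Write $\mu_n/t$ for the power series $p^{-n}\mu_n/\log(1+\mu_n)$ in $\mu_n$. Given $F\in t^{-m}\bB$, choose $a\in\bA[1/p]$ congruent to $(t^mF)(\mu_n/t)^m$ modulo $\mu_n^{m+1}$, and put
\[
\pol_n(F)=\mu_n^{-m}a\in\widetilde E,\qquad \pol=\pol_0.
\]
As $\mu_n\in\fn$, this is independent of $a$ and $m$. The map $\pol$ is $\sG_K$-equivariant, is continuous on each $t^{-m}\bB$, and is the identity on $L$.
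\end{construction}

\begin{lemma}\label{LemRes}
For $F\in\bB[1/t]$ we have $\pol(F)-\phi^{-1}\pol(\phi F)=\res(F)$ in $\widetilde E$.
\end{lemma}

\begin{proof}
The left side is $\pol_0(F)-\pol_f(F)$. Let $a$ and $a'$ be the numerators chosen for $\pol_n(F)$ and $\pol_{n+1}(F)$. Then $a-\xi_n^ma'=\mu_{n+1}^{m+1}c$ with $c\in\bA[1/p]$. Hence $\pol_n(F)-\pol_{n+1}(F)=\xi_n^{-m}\mu_{n+1}c$ is killed by $\xi_n^m$. As $\mu_{n+1}$ is invertible in $(\bA/\xi_n^m)[1/p]$, this difference is the polar part of $F$ at $\xi_n$. Now sum over $0\le n<f$.
\end{proof}

\begin{lemma}\label{LemPolar}
Let $V$ be a family of type $h$. The $F_{\sigma,x}$ are the fibres of a subbundle $F_\sigma\subset D$. Suppose that trivializations $\lambda_\sigma\colon D/F_\sigma\cong A$ are given. Then there are $\sG_K$-invariant elements $e_\sigma\in V\hot E[\xi_\sigma^{h_\sigma}]$, non-zero at every point, such that
\begin{equation}\label{EqKey}
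\pol(\delta)-\phi^{-1}\pol(\Phi\delta)=\sum\nolimits_\sigma\lambda_\sigma(\delta)\,e_\sigma\qquad\text{for all }\delta\in D.
\end{equation}
\end{lemma}

\begin{proof}
The $\sigma$-component of $\res$ is an $A$-linear map from $D$ to the orthonormalizable module $V\hot E[\xi_\sigma^m]$. At each point it has kernel $F_{\sigma,x}$ and its image is killed by $\xi_\sigma^{h_\sigma}$. As $A$ is reduced, its $2\times2$-minors vanish. So it factors through a projective quotient of rank one, and its image is killed by $\xi_\sigma^{h_\sigma}$. Let $e_\sigma$ be the image of $\lambda_\sigma^{-1}(1)$ and apply Lemma~\ref{LemRes}.
\end{proof}

The $e_\sigma$ have their poles on different $\phi$-orbits. They are therefore independent over $L[\phi^{\pm1}]$, but we need much more. The proof reduces the claim to the injectivity of the Bloch--Kato exponential.

\begin{proposition}\label{PropIndep}
Let $V$ be non-ordinary and $x\in\Sp A$. Then the $e_\sigma(x)\in V_x\otimes_LE$ are linearly independent over the field $\kappa(x)\otimes_L\cK$.
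\end{proposition}

\begin{proof}
After enlarging $L$ we may assume $A=L$. Let $V^\circ\subset V$ be a stable lattice with reduction $\overline V$. Put $Y=(V^\circ\otimes_\cO\widetilde E^\circ)^{\sG_K}$. This is a complete module over $\cO\langle\phi^{\pm1}\rangle$, and $e_\sigma\in Y[1/p]$.

\smallskip\noindent
1. Let $F=k'(\!(y^{1/p^\infty})\!)\subset C^\flat$ be the tilt of the completion of a finite extension of $K(\mu_{p^\infty})$ which trivializes $\overline V$. By Ax's theorem \cite{Ax}, the distance from $z\in\overline F$ to the perfect field $F$ equals the largest distance between two conjugates of $z$. So the ${\rm Gal}(\overline F/F)$-invariants of $C^\flat/\fm$ are $F/\fm_F$, and
\[
Y/\varpi\subset\overline V\otimes_kF/\fm_F=(\overline V\otimes_kk')\oplus\bigoplus\nolimits_{r\in\Z[1/p],\,r<0}\overline V\otimes_kk'y^r.
\]
The first summand is finite. The remaining sum is free over $k_L[\phi^{\pm1}]$, because $\phi$ permutes the exponents freely. Therefore every submodule of $Y/\varpi$ of finite rank is finitely generated.

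\smallskip\noindent
2. Suppose that the $\cK$-span $U\subset V\otimes E$ of the $e_\sigma$ has dimension less than $d$. Its preimage $Y_0\subset Y$ is closed and saturated. The map from $Y_0/\varpi$ to the reduction of the unit ball of $U$ has kernel in $\overline V\otimes_kk'$. So $Y_0/\varpi$ has rank less than $d$, and by step~1 it is finitely generated. Hence $Y_0$ is a finitely generated $\cO\langle\phi^{\pm1}\rangle$-module of rank less than $d$. We obtain a non-trivial relation $\sum f_\sigma e_\sigma=0$ in $Y[1/p]$ with $f_\sigma\in L\langle\phi^{\pm1}\rangle$.

\smallskip\noindent
3. Since $V$ is non-ordinary, $D^{\Phi=1}=0$. By Lemma~\ref{LemK} we have $Y^{\phi=1}\subset V^{\sG_K}=0$. After dividing the relation by a power of $\phi-1$ we may thus assume that the $c_\sigma=f_\sigma(1)$ are not all zero. Then
\[
0\ne\sum c_\sigma e_\sigma=(1-\phi^{-1})y_1\qquad\text{for some }y_1\in Y[1/p].
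\]
By \eqref{EqFund} there is $z\in V\otimes\bB[1/t]^{\phi=1}$ with $\res(z)=\sum c_\sigma e_\sigma$. Lemmas~\ref{LemRes} and~\ref{LemK} show that $y_1-\pol(z)\in V$. After adding an element of $V$ to $z$ we have $\pol(z)=y_1$. For $\gamma\in\sG_K$ the element $\gamma z-z$ is killed by $\res$, so it lies in $V$. It is also killed by $\pol$, so it is zero. Thus $z\in D^{\Phi=1}=0$, which contradicts $\res(z)\neq0$.
\end{proof}

\section{A Banach representation of the mirabolic group}

Let $H\subset G$ be the group generated by $\diag(\pi,1)$ and the matrices $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ for $b\in K$. We shall let $H$ act on the $L$-Banach space
\[
\T=\breve L\hot_L\bigl(E\hot_\cK\cdots\hot_\cK E\bigr)\qquad(d\text{ factors}),
\]
with $\diag(\pi,1)$ acting as the scalar $\phi\in\cK$. The group $\sG_K^d$ acts on $\T$ factor by factor, and trivially on $\breve L$.

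Consider the Lubin--Tate group with logarithm $\sum_{j\ge0}\pi^{-j}X^{q^j}$ and its character $\chi\colon\sG_K\to\cO_K^\times$. A generator of its Tate module gives an element $x_0\in\fm$ with $\sG_K\cdot x_0\subset k[\![x_0]\!]$. The period $t_\pi=\sum_{j\in\Z}\pi^{-j}[x_0]^{q^j}$ lies in $tB^+_{\rm dR}$ and satisfies $\gamma t_\pi=\chi(\gamma)t_\pi$; see \cite[\S\,4.4]{FF}. For $\gamma=(\gamma_i)\in\sG_K^d$ we put $\chi(\gamma)=\prod_i\chi(\gamma_i)$.

Let $R$ be the $(p,X_1,\dots,X_d)$-adic completion of $\cO_{\breve L}[X_1^{1/p^\infty},\dots,X_d^{1/p^\infty}]$, and think of $X_i$ as $[x_0]$ in the $i$-th factor. The group $\sG_K^d$ and the partial Frobenii $\phi_i\colon X_i\mapsto X_i^q$ act $\cO_{\breve L}$-linearly on $R$. Let $\mathcal R$ be the completion of $R[1/p]$ for the Gauss norms of radius less than $1$. Choose $u\in\cO_{\breve K}^\times$ with $(1\otimes\Fr^f)(u)=q\pi^{-d}u$, where $\breve K=K\otimes_{K_0}\breve K_0$. Extend $\sigma$ to $\sigma\otimes\Fr^{-n(\sigma)}\colon\breve K\to\breve L$, and put
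\[
t_\sigma(X)=\sum_{j\in\Z}\sigma(\pi)^{-j}X^{q^j/p^{n(\sigma)}},\qquad
\tau_\sigma=p^{n(\sigma)}\sigma(u)\prod_{i=1}^dt_\sigma(X_i)\in\mathcal R.
\]

\begin{lemma}\label{LemPsi}
There is a homomorphism $\Psi\colon K\to R^\times$, non-trivial modulo $\varpi$ and symmetric in the $X_i$, such that
\[
\log\Psi(b)=\sum\nolimits_\sigma\sigma(b)\tau_\sigma,\qquad \phi_i\Psi(b)=\Psi(\pi b),\qquad\gamma\Psi(b)=\Psi(\chi(\gamma)b).
\]
Moreover $\Psi(b)\to1$ in $R$ as $b\to0$.
\end{lemma}

\begin{proof}
On elements $y\in R/\varpi$ with constant term $1$, the map $y\mapsto\log[y]\in\mathcal R$ is a continuous homomorphism. It is injective, because $[y]^{p^n}=\exp(p^n\log[y])$ for a fixed Gauss norm and $n\gg0$. For the Artin--Hasse exponential we have $\log[{\rm AH}(z)]=\sum_{i\in\Z}p^{-i}[z]^{p^i}$.

For $\nu\in\Z^d$ put $|\nu|=\sum\nu_i$ and $X^{q^\nu}=\prod X_i^{q^{\nu_i}}$, and let $a_\nu={\rm Tr}_{\breve K/\breve K_0}(bu\pi^{-|\nu|})$. The choice of $u$ gives $a_{\nu+(1,\dots,1)}=q^{-1}\Fr^f(a_\nu)$. Hence
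\[
\sum_\sigma\sigma(b)\tau_\sigma=\sum_{n=0}^{f-1}\sum_{\nu\in\Z^d}p^n\Fr^{-n}(a_\nu)\bigl(X^{q^\nu}\bigr)^{1/p^n}
=\sum_{0\le|\nu|<d}\ \sum_{i\in\Z}p^{-i}\Fr^i(a_\nu)\bigl(X^{q^\nu}\bigr)^{p^i}.
\]
Write $a_\nu=\sum_lp^l[a_{\nu,l}]$. The last expression is the logarithm of
\[
\Psi(b):=\Bigl[\ \prod\nolimits_{0\le|\nu|<d}\ \prod\nolimits_l{\rm AH}\bigl(a_{\nu,l}X^{q^\nu}\bigr)^{p^l}\Bigr].
\]
The product converges because the degree of $X^{q^\nu}$ tends to infinity on the strip $0\le|\nu|<d$. It is symmetric, and it tends to $1$ as $b\to0$. The other assertions follow from the injectivity of $\log[\,\cdot\,]$, since $\tau_\sigma\ne0$, $\phi_i\tau_\sigma=\sigma(\pi)\tau_\sigma$ and $\gamma\tau_\sigma=\sigma(\chi(\gamma))\tau_\sigma$.
\end{proof}

\begin{construction}
Every element of $E^\circ/\varpi^n$ is killed by a power of $[x_0]$. So $R$ acts on $\cO_{\breve L}\otimes_\cO(E^\circ/\varpi^n)^{\otimes_\cO d}$. The ring $\cO_\cK/\varpi^n$ is a localization of $(\cO/\varpi^n)[\phi^{\pm1}]$. Hence the coinvariants of this module under all $\phi_i\phi_j^{-1}$ are $\T^\circ/\varpi^n$, where $\T^\circ$ is the unit ball of $\T$. As $\Psi(b)$ is fixed by the $\phi_i\phi_j^{-1}$, multiplication by it descends to an isometry $n(b)$ of $\T$. We have
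\begin{equation}\label{EqComm}
\phi\, n(b)=n(\pi b)\,\phi,\qquad\gamma\, n(b)=n(\chi(\gamma)b)\,\gamma.
\end{equation}
This defines the action of $H$. For a family $V$ put $\T_V=V^{\otimes_Ad}\hot_L\T$, with the diagonal action of $\sG_K^d$.
\end{construction}

Call $y\in\T_V$ \emph{analytic} if $b\mapsto n(b)y$ is locally $\Q_p$-analytic. The analytic vectors form an $A[H]$-submodule. It carries commuting operators $\partial_\sigma$ with $n(b)y=\exp(\sum\sigma(b)\partial_\sigma)y$ for small $b$, and $\phi\partial_\sigma=\sigma(\pi)\partial_\sigma\phi$.

Let $\bS$ be the submodule of analytic vectors killed by all $\partial_\sigma^{h_\sigma}$. On $\bS$ the operators $\phi$ and
\[
n^\infty(b)=n(b)\exp\bigl(-\textstyle\sum_\sigma\sigma(b)\partial_\sigma\bigr)
\]
define a second action of $H$, which is smooth. Let $\epsilon_m$ be the projector onto the vectors fixed by $n^\infty(\pi^m\cO_K)$. Then $\phi\epsilon_m=\epsilon_{m+1}\phi$.

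\begin{lemma}\label{LemAn}
Let $y_i\in V\hot E$ be killed by regular elements $\omega_i$, and put $y=y_1\otimes\dots\otimes y_d\in\T_V$.
\begin{enumerate}
\item[(a)] The vector $y$ is analytic.
\item[(b)] There is an integer $m_0$, independent of $y$, with the following property. If $\omega_1,\dots,\omega_d$ are the elements $\xi_\sigma^{h_\sigma}$ in some order, then $y\in\bS$, $\epsilon_{m_0+1}y=y$ and $\epsilon_{m_0}y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Q$ be the $p$-adic completion of $\cO_{\breve L}\otimes_\cO\bigotimes_i\bA/\omega_i$. It is torsion free and the $X_i$ are nilpotent in $Q/p$. So there are continuous maps $R\to Q$ and $\mathcal R\to Q[1/p]$, and $\Psi(b)=\exp(\sum\sigma(b)\tau_\sigma)$ in $Q$ for small $b$. Multiplication by $\otimes_i\omega_i^{-1}$ is a bounded map $V^{\otimes d}\hot Q[1/p]\to\T_V$ whose image contains $y$. It transforms $\Psi(b)$ into $n(b)$. Thus $y$ is analytic, and $\partial_\sigma$ corresponds to $\tau_\sigma$.

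(b) Under $1\otimes\Fr^{n(\sigma)}$ the element $t_\sigma([x_0])$ corresponds to $t_\pi$. So it is a multiple of $\xi_\sigma$ in $(\bA/\xi_\sigma^{h_\sigma})[1/p]$. Hence $\tau_\sigma^{h_\sigma}=0$ in $Q[1/p]$, and $y\in\bS$.

The projector $\epsilon_m$ is given by an idempotent of $Q[1/p]$, namely the average over $\pi^m\cO_K$ of the smooth character $\Psi(b)\exp(-\sum\sigma(b)\tau_\sigma)$. This idempotent is fixed by $\sG_K^d$. Let $Q_1$ be the quotient of $Q$ in which each $\xi_\sigma^{h_\sigma}$ is replaced by $\xi_\sigma$. The kernel of $Q\to Q_1$ is nilpotent, and $Q_1[1/p]$ is the completed tensor product of $\breve L$ and the algebras $L\otimes_{\sigma,K}C$. By the Ax--Sen--Tate theorem, applied to one factor at a time, its ring of $\sG_K^d$-invariants is the field $\breve L$. So each idempotent is $0$ or $1$. They increase with $m$, and they equal $1$ for $m\gg0$.

Suppose that they all equal $1$. Then $\Psi(b)=1$ in $Q_1$ for all $b$. The monomials of sufficiently small degree are linearly independent in $Q_1/\varpi$, even modulo the other monomials. So the orders of vanishing of the series $\Psi(b)-1\in R/\varpi$ have a positive lower bound. This is absurd, as $\Psi(p^{-n}b)-1=(\Psi(b)-1)^{1/p^n}$ in $R/\varpi$ and $\Psi$ is non-trivial. Hence $m_0$ exists. It does not depend on the order of the $\omega_i$ because $\Psi$ is symmetric.
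\end{proof}

\section{The analytic family of norms}

\begin{definition}
Let $\Pi(V)$ be the Banach $A$-module of bounded continuous functions $F\colon G\to\T_V$ such that
\[
F(h'g)=h'F(g)\quad(h'\in H),\qquad F\bigl(\diag(\chi(\gamma),1)\,g\bigr)=\gamma F(g)\quad(\gamma\in\sG_K^d).
\]
The group $G$ acts on it isometrically by right translation.
\end{definition}

\begin{theorem}\label{ThmA}
Let $V$ be a non-ordinary family of type $h$ over $A$. Assume that the line bundles $D/F_\sigma$ are trivial. Then there is an $A[G]$-linear map $\iota\colon\BS(V)\to\Pi(V)$ such that the induced map $\BS(V_x)\to\Pi(V_x)$ is injective for every $x\in\Sp A$. It defines an analytic family of invariant norms on $\BS(V)$.
\end{theorem}

\begin{proof}
Put $S=A[\phi^{\pm1}]$. Antisymmetrization is an $S$-linear map $\bigwedge^d_S(V\hot E)\to\T_V$. Order $\Sigma$ and let $\be$ be the image of $\phi^{-m_0}\bigwedge_\sigma e_\sigma$. It is fixed by $\sG_K^d$. By Proposition~\ref{PropIndep} and Lemma~\ref{LemAn},
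\begin{equation}\label{Eqe}
\be(x)\ne0\ \text{ for all }x,\qquad \be\in\bS,\qquad\epsilon_1\be=\be,\qquad\epsilon_0\be=0.
\end{equation}
An element of $S$ which is non-zero at every $x$ acts injectively on $\T_V$. Indeed it is invertible on each fibre by Lemma~\ref{LemK}, and $A$ is reduced.

\medskip\noindent
1. We first find an analytic vector $w$ with
\begin{equation}\label{Eqw}
\phi w-(\tr\Phi)\,w+(\det\Phi)\,\phi^{-1}w=\be.
\end{equation}
Put $D_S=D\otimes_AS$ and let $\mathcal N$ be the cokernel of
\[
D_S\longrightarrow D_S\oplus S^\Sigma,\qquad\delta\longmapsto\bigl((1-\phi^{-1}\Phi)\delta,\;(-\lambda_\sigma(\delta))_\sigma\bigr).
\]
Every maximal ideal of $S$ lies over a point of $\Sp A$. By Lemma~\ref{LemEigen} the map is injective modulo every maximal ideal. So it is split injective, and $\mathcal N$ is projective of rank $d$. The presentation gives a generator $w_0$ of $\bigwedge^d\mathcal N$, and the wedge product of the basis vectors of $S^\Sigma$ equals $\det(1-\phi^{-1}\Phi)\,w_0$.

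By \eqref{EqKey}, the map $\pol$ on $D$ and the elements $e_\sigma$ define an $S$-linear map $\mathcal N\to V\hot E$. Let $w\in\T_V$ be the image of $\phi^{-m_0-1}w_0$. It satisfies \eqref{Eqw} and is fixed by $\sG_K^d$. Every element in the image of $\mathcal N$ is killed by a regular element, so $w$ is analytic by Lemma~\ref{LemAn}(a).

\medskip\noindent
2. We show that $w\in\bS$ and $\epsilon_0w=w$. Apply $\partial_\sigma^{h_\sigma}$ to \eqref{Eqw}. With $c=\sigma(\pi)^{h_\sigma}$ we find that $\partial_\sigma^{h_\sigma}w$ is killed by $c^{-1}\phi-\tr\Phi+c(\det\Phi)\phi^{-1}$. So it vanishes, and $w\in\bS$.

In particular $\epsilon_mw=w$ for some $m$. If $m\ge1$, then \eqref{Eqe} and \eqref{Eqw} show that $\epsilon_m\phi w=\phi w$, that is, $\epsilon_{m-1}w=w$. By descending induction $\epsilon_0w=w$. Applying $q\epsilon_0$ to \eqref{Eqw} now gives
\begin{equation}\label{EqHecke}
\sum\nolimits_{b\in\cO_K/\pi}n^\infty(b)\,\phi w+q(\det\Phi)\,\phi^{-1}w=q(\tr\Phi)\,w.
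\end{equation}

\medskip\noindent
3. We define $\iota$. The group $H\times\pi^\Z$, with $\pi^\Z$ central, acts transitively on $G/G_0$ with stabilizer $n(\cO_K)$. So $[1]\mapsto w$ extends to a map $A[G/G_0]/(Z-q\det\Phi)\to\bS$ which is equivariant for the smooth action of $H$. By \eqref{EqHecke} it factors through a map $\beta^\infty\colon{\rm sm}(V)\to\bS$.

Let $v_0\in\Lambda$ be a lowest weight vector. It is fixed by $\diag(K^\times,1)$. For the derived action of $n(K)$, the module $\Lambda$ is free over $L[\partial_\sigma:\sigma\in\Sigma]/(\partial_\sigma^{h_\sigma})_\sigma$ with basis $v_0$. Therefore
\[
\beta(\partial^{\,i}v_0\otimes m)=\partial^{\,i}\beta^\infty(m)\qquad(i\in\mathbb N^\Sigma)
\]
defines a map $\beta\colon\BS(V)\to\T_V$ which is equivariant for the isometric action of $H$. Put $\iota(m)(g)=\beta(gm)$.

This function of $g$ is continuous. It is bounded, because $G=H\pi^\Z G_0$, the centre acts isometrically by \eqref{EqDet}, and $G_0$ is compact. For $\gamma\in\sG_K^d$ the map $\gamma\circ\beta\circ\diag(\chi(\gamma),1)^{-1}$ is $A[H]$-linear by \eqref{EqComm}. It agrees with $\beta$ on $v_0\otimes[1]$, which generates $\BS(V)$ over $A[H]$. So it equals $\beta$, and $\iota$ takes values in $\Pi(V)$.

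\medskip\noindent
4. Suppose that $\iota$ is not injective at $x$. Its kernel there is a subrepresentation, so $\beta^\infty_x$ factors through a proper quotient of ${\rm sm}(V_x)$. Then $n^\infty(K)$ acts trivially on the image of $\beta_x^\infty$. This image contains $\be(x)$ by \eqref{Eqw}, which contradicts \eqref{Eqe}.

Finally choose an orthonormal basis of $\T_V$ over $A$. Let $\mathcal F$ consist of the coordinates of the maps $\beta\circ g$ for $g\in G$. By steps~3 and~4 this set satisfies Definition~\ref{DefAn}.
\end{proof}

\section{The boundary of the admissible locus}

In this section $K=\Q_p$ and $p\ge5$, and $h\ge1$ is an integer. For a classical point $a$ of the Berkovich open unit disc $\mathbb D$ over $L$, let $V_a$ be the crystalline representation with weights $0,h$ and
\[
\det\Phi=p^{-h},\qquad\tr\Phi=p^{-h}a.
\]
These are the absolutely irreducible crystalline representations with these weights and determinant $\chi_{\rm cyc}^h$. We write $\overline V_a$ for the semisimplified reduction over $\overline\F_p$, taken up to automorphisms of $\overline\F_p$. The loci on which it is constant were studied by Rozensztajn \cite{Ro}.

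Formula \eqref{EqBS} defines a family $\BS_U$ over every affinoid $U$ in the closed unit disc, whether or not $U$ carries a Galois representation. Let $M^\circ$ be the compact induction of $\Sym^{h-1}\cO^2$ from $G_0p^\Z$ to $G$, with $p$ acting trivially. It is a finitely generated $\cO[G]$-module, and its image generates $\BS_U$ over $\cO(U)$. Let $\Theta_a$ be the $\cO_{\kappa(a)}$-span of its image in the fibre at $a$. We use the following theorem of Berger and Breuil \cite{BB} and Berger \cite{Be}.

\begin{quote}
For all but finitely many $a$, the representation $\Theta_a/p$ has finite length, and its irreducible constituents over $\overline\F_p$ are those attached to $\overline V_a$ by Breuil's correspondence.
\end{quote}
In that correspondence any one constituent determines the Galois representation.

\begin{proposition}\label{PropObs}
Let $\eta$ be any point of $\mathbb D$ and let $U$ be a connected affinoid neighbourhood of $\eta$. If $\BS_U$ has a non-zero bounded linear form, then $\overline V_a$ is constant for $a$ in a neighbourhood of $\eta$, with finitely many exceptions independent of $\eta$.
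\end{proposition}

\begin{proof}
Let $\ell$ be the form. It is bounded on $M^\circ$. If $\eta$ is classical, we divide $\ell$ by the largest possible power of its minimal polynomial. After scaling we may then assume in all cases that $|\ell(m_0)(\eta)|>1$ for some $m_0\in M^\circ$.

Choose an affinoid neighbourhood $U_1$ of $\eta$ in the interior of $U$. The restriction $\cO(U)\to\cO(U_1)$ is completely continuous and $L$ is locally compact. So $\ell(M^\circ)$ is relatively compact in $\cO(U_1)$. For $x\in U_1$ put
\[
M_x=\{m\in M^\circ:|\ell(m)(x)|\le1\}.
\]
By compactness, $M'=\bigcap_{x\in U_1}M_x$ has finite index in $M^\circ$. The condition $|\ell(m)(x)|>1$ is open in $x$ and depends only on the coset $m+M'$. Therefore $M_x\subset M_\eta$ for all $x$ near $\eta$.

The module $M^\circ/\bigcap_{g}gM_\eta$ is non-zero and finitely generated over $\Z_p[G]$. Choose an irreducible quotient $\tau$. Choose also $n$ such that $p^n\ell$ is bounded by $1$ on $M^\circ$. For a classical point $a$ near $\eta$, the kernel of $M^\circ\to\Theta_a/p^n$ lies in $M_a\subset M_\eta$. Being $G$-stable, it lies in $\bigcap_ggM_\eta$. So $\tau$ is a subquotient of $\Theta_a/p^n$, and hence of $\Theta_a/p$. As $\tau$ does not depend on $a$, the theorem quoted above concludes the proof.
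\end{proof}

For a semisimple residual representation $\bar\rho$, let $\mathscr X(\bar\rho)$ be the Berkovich generic fibre of Kisin's framed crystalline deformation ring \cite{Ki} with weights $0,h$ and determinant $\chi_{\rm cyc}^h$. We regard it as a space over $L$. By the comparison in \cite[\S\,8]{HH}, it is the corresponding part of the framed admissible locus. We say that $\eta$ \emph{lies under the admissible locus} if it is in the image of the map $a\colon\mathscr X(\bar\rho)\to\mathbb A^1$ for some $\bar\rho$.

\begin{theorem}\label{ThmB}
For a point $\eta\in\mathbb D$ of type~$2$ the following are equivalent.
\begin{enumerate}
\item[(a)] For some affinoid neighbourhood $U$ of $\eta$ there is an analytic family of invariant norms on $\BS_U$.
\item[(b)] For some connected affinoid neighbourhood $U$ of $\eta$ there is a non-zero bounded linear form on $\BS_U$.
\item[(c)] Only finitely many $\overline V_a$ occur in some neighbourhood of $\eta$.
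\item[(d)] The point $\eta$ lies under the admissible locus.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (a)$\Rightarrow$(b) is clear, and (b)$\Rightarrow$(c) is Proposition~\ref{PropObs}.

Assume (c). Over a finite extension, each $V_a$ has a lattice with semisimple reduction. So the classical points near $\eta$ are covered by finitely many of the spaces $\mathscr X(\bar\rho)$. Each of these has finitely many connected components. On the other hand, a neighbourhood of $\eta$ contains infinitely many connected components of $\mathbb A^1\smallsetminus\{\eta\}$. Hence the image of some connected component of some $\mathscr X(\bar\rho)$ meets two of them. It must then contain $\eta$, which is (d).

Assume (d). The space $\mathscr X(\bar\rho)$ has no boundary. By \cite[\S\,3.3]{Ki} it is formally smooth over the stack of filtered $\phi$-modules. An irreducible filtered $\phi$-module with our fixed determinant deforms with $a$. So the map $a$ is smooth over $\mathbb D$, and it has sections \'etale locally on its image \cite[\S\,3.5]{Bk}. We obtain a connected affinoid neighbourhood $U$ of $\eta$ and a finite \'etale cover $U'\to U$ which lifts to $\mathscr X(\bar\rho)$. After shrinking $U$, Theorem~\ref{ThmA} applies to the resulting family over $U'$. Restrict the linear forms so obtained to $\BS_U$, and compose them with a finite generating set of $\Hom_{\cO(U)}(\cO(U'),\cO(U))$. This gives (a).
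\end{proof}

\section{The universal Banach representation of $\GL_n(\Q_p)$}

Now let $G=\GL_n(\Q_p)$ with $p\ge5$. Let $\Lambda$ be the algebraic representation of highest weight $\xi$, with a $\GL_n(\Z_p)$-stable lattice. Let $M$ and $M^\circ$ be their compact inductions to $G$, and put $\cH={\rm End}_G(M)$. The universal Banach representation $\widehat M$ is the completion of $M$ with respect to $M^\circ$. The Banach--Hecke algebra $\cB$ is the completion of $\cH$ for the operator norm. The space $\Sp\cB$ is a product of $n-1$ closed discs and a circle; see \cite{ST,BS} and \cite[\S\,9]{HH}. In particular $\cB$ is an integral domain of dimension $n$.

\begin{theorem}\label{ThmC}
If $\xi_i-\xi_{i+1}\ge p$ for some $i$, then every continuous $\cB$-linear map $\widehat M\to\cB$ is zero.
\end{theorem}

We begin with the case of rank one, in the notation of the previous section.

\begin{lemma}\label{LemRk1}
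Let $h\ge p+1$ and let $U$ be the closed unit disc. Then every bounded linear form on $\BS_U$ is zero.
\end{lemma}

\begin{proof}
Otherwise Proposition~\ref{PropObs} applies at every point of the connected space $\mathbb D$, and only finitely many $\overline V_a$ occur. We show that this is false.

The representation $\Sym^{h-1}\F_p^2$ of $\GL_2(\F_p)$ has a constituent $\Sym^m\otimes\det$ with $0\le m\le p-1$. For $h-1=p$ take the quotient by $\langle X^p,Y^p\rangle$. For $h-1>p$ take an irreducible quotient of the subrepresentation generated by $(X^pY-XY^p)X^{h-p-2}$. Let $\omega$ be the reduction of $\chi_{\rm cyc}$. For $c\in\overline\F_p^\times\smallsetminus\{\pm1\}$ this constituent is a Serre weight of a non-split extension
\[
\bar\rho_c=\begin{pmatrix}\omega^{m+2}\,{\rm unr}(c)&*\\0&\omega\,{\rm unr}(c^{-1})\end{pmatrix}.
\]
The Breuil--M\'ezard conjecture, proved for such representations in \cite{Pa}, shows that $\bar\rho_c$ has a crystalline lift with weights $0,h$ and determinant $\chi_{\rm cyc}^h$. A reducible lift would have an unramified quotient, and $\bar\rho_c$ has none. So the lift is some $V_a$. As $c$ varies we get infinitely many reductions.
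\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
Let $G_1\subset G$ be the standard Levi subgroup with one block $\GL_2$ at the indices $i,i+1$ and all other blocks of size one. Let $N$ be the upper unipotent radical, $N_0=N(\Z_p)$, and let $\overline P=G_1\overline N$ be the opposite parabolic subgroup. Then $\Lambda^N=\Sym^{h-1}\otimes\,\vartheta$, where $h=\xi_i-\xi_{i+1}+1$ and $\vartheta$ is an algebraic character of $G_1$.

Put $A=L\langle a,z_1^{\pm1},\dots,z_{n-1}^{\pm1}\rangle$. Inflate the family of Lemma~\ref{LemRk1} to $G_1$. Twist it by the unitary character $\vartheta|\vartheta|$ and by the character $\prod_jz_j^{v_p(\det_j)}$, where $\det_j$ is the determinant of the $j$-th block. We obtain an $A[G_1]$-module $J=\Lambda^N\otimes J^\infty$, with $J^\infty$ smooth and generated by a spherical vector. The centre of $G_1$ acts on $J$ through $(A^\circ)^\times$. By specializing the $z_j$ and applying Lemma~\ref{LemRk1}, we see that every bounded linear form on $J$ is zero.

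\medskip\noindent
1. Consider the unnormalized smooth induction $I=\Lambda\otimes\Ind_{\overline P}^GJ^\infty$. Its spherical vector defines a homomorphism $\cH\to A$ and a map $M\otimes_\cH A\to I$. The Satake parameters are algebraically independent. So over the fraction field $\mathbb L$ of $A$ this map is an isomorphism of irreducible representations.

We claim that $\cH\to A$ extends to an injection $\cB\to A$. At a classical point $x$ with $|a(x)|=1$, the representation $J_x$ is ordinary. It maps non-trivially to a continuous principal series of $G_1$ induced from a unitary character. As $\Lambda_{\overline N}\cong\Lambda^N$, we get by induction a non-zero bounded map from $M$ to a unitary representation of $G$, on which $\cH$ acts through $x$. Hence $|\theta(x)|\le\|\theta\|$ for $\theta\in\cH$. These points compute the Gauss norm of $A$, so the homomorphism extends to $\cB$. The morphism $\Sp A\to\Sp\cB$ has finite fibres and both spaces have dimension $n$. As $\cB$ is a domain, the extension is injective.

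\medskip\noindent
2. For $y\in J^\infty$ let $f_y$ be the function supported on $\overline PN_0$ with value $y$ on $N_0$. Define $j\colon J\to I$ by $j(v\otimes y)=v\otimes f_y$. If $g_1\in G_1$ satisfies $g_1N_0g_1^{-1}\subset N_0$, then
\[
j(g_1s)=\sum\nolimits_{\nu\in N_0/g_1N_0g_1^{-1}}\nu g_1\,j(s)\qquad(s\in J),
\]
because $N$ fixes $\Lambda^N$. Every $g_1$ has this property after multiplication by a central element of $G_1$. Thus $j(G_1s)\subset A^\circ[G]\,j(s)$ for all $s\in J$.

\medskip\noindent
3. Let $\ell\colon\widehat M\to\cB$ be continuous and $\cB$-linear. It induces a linear form $\ell_{\mathbb L}$ on $I\otimes_A\mathbb L$, which is $A$-valued and bounded on the image of $M^\circ\otimes A^\circ$. Choose finitely many generators $s_r$ of the $A[G_1]$-module $J$, and $0\ne c\in A$ such that all $c\,j(s_r)$ lie in this image. By step~2, for every $g\in G$ the map $s\mapsto\ell_{\mathbb L}(g\,c\,j(s))$ is a bounded $A$-valued linear form on $J$. So it is zero. The translates of $j(J)$ span the irreducible representation $I\otimes_A\mathbb L$, hence $\ell_{\mathbb L}=0$. By step~1 this implies $\ell=0$.
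\end{proof}

\section{Applications}

We return to $G=\GL_2(K)$ with $K$ and $p$ arbitrary, and to the questions of \cite[\S\,10]{HH}.

\medskip\noindent
{\bf Non-vanishing of the fibres.}
Let $\zeta$ be a classical point of $\Sp\cB$. By \cite[Proposition~3.2]{BS}, or by \cite[\S\,9]{HH}, it is the image under $\alpha$ of a crystalline representation $V$. If $V$ is non-ordinary, Theorem~\ref{ThmA} over a point gives an invariant norm on $\BS(V)$. Otherwise $\Phi$ has an eigenvalue $c$ with $|c|=1$. Then \eqref{EqHecke} holds for $w=1$ in the character of $H$ with $\phi=c$ and $n(b)=1$, and we get a non-zero bounded linear form. In both cases the fibre of $\widehat M$ at $\zeta$ is non-zero, as conjectured in \cite{ST,BS}.

\medskip\noindent
{\bf The fibres of $\alpha$.}
Let $\Omega$ be the space of bounded continuous $H$-equivariant functions $G\to\T$. The formula $(\gamma F)(g)=\gamma F(\diag(\chi(\gamma),1)^{-1}g)$ defines an action of $\sG_K^d$ on $\Omega$ which commutes with $G$. For $A=L$ we have $\Pi(V)=(V^{\boxtimes d}\otimes\Omega)^{\sG_K^d}$.

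Let $V$ be absolutely irreducible with $\alpha(V)=\zeta$. The representation $\BS(V)$ depends only on $\zeta$, and we denote it by $\BS(\zeta)$. The map $\iota$ of Theorem~\ref{ThmA} is then a non-zero, and hence injective, $\sG_K^d$-equivariant map
\[
(V^\vee)^{\boxtimes d}\longrightarrow\Hom_G\bigl(\BS(\zeta),\Omega\bigr).
\]
The target depends only on $\zeta$. So all the absolutely irreducible representations in the fibre $\alpha^{-1}(\zeta)$ occur in one space of equivariant maps from $\BS(\zeta)$ to a fixed Banach space. Each of them is recovered from the Galois action on the maps which define its norm. Whether the equivalence class of the norm alone determines $V$ for $K\ne\Q_p$ is not decided by our method.

\end{document}
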